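\documentclass{amsart}
\usepackage{amssymb,amsmath}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\Arg}{\operatorname{Arg}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\dv}{\operatorname{div}}

\begin{document}

\title[Foliations by straight lines]{A note on the absolute continuity of foliations by straight lines}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every continuous foliation of an open subset of $\R^3$ by straight lines is absolutely continuous. The same holds in $\R^n$ for flat leaves of codimension two.
\end{abstract}

\maketitle

\section{Introduction}

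Let $1\le d<n$ and let $\Omega\subset\R^n$ be open. Consider a continuous field $p\mapsto V(p)$ of linear subspaces of codimension $d$ on $\Omega$. The \emph{leaf} through $p$ is the component of $p$ in $\Omega\cap(p+V(p))$. If $V$ is constant on every leaf, we say that the leaves form a \emph{continuous flat foliation}. The case $d=n-1$ is that of a foliation by straight lines.

Such a foliation is described locally by a \emph{chart} $(U,I,c)$. Here $U\subset\R^d$ is open, $I\subset\R^{n-d}$ is an open convex set containing $0$, and $c(x):\R^{n-d}\to\R^d$ is a linear map depending continuously on $x\in U$. We set
\begin{equation}
F_t(x):=x+c(x)t,\qquad \Phi(x,t):=(F_t(x),t),
\end{equation}
and we require that
\begin{equation}\label{inj}
F_t\text{ is injective on }U\text{ for every }t\in I.
\end{equation}
The leaves of the chart are the sets $\Phi(\{x\}\times I)$. The foliation is \emph{absolutely continuous} if every chart carries a Radon measure $\nu$ on $U$ with the following property: a Borel set $E\subset\Phi(U\times I)$ is Lebesgue null if and only if $\{t:\Phi(x,t)\in E\}$ is Lebesgue null for $\nu$-almost every $x$.

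\begin{question}[Fubini's theorem for flat leaves]\label{question}
Is every continuous flat foliation absolutely continuous?
\end{question}

For $d=1$ the answer is yes, because \eqref{inj} forces $c$ to be Lipschitz. For $d\ge2$ the map $c$ may be nowhere differentiable, and we know of no earlier answer in any such codimension. We settle the case $d=2$, which includes lines in $\R^3$.

\begin{theorem}\label{main}
Let $n\ge3$ and $d=2$, and let $(U,I,c)$ be a chart. There exist a Radon measure $\nu$ on $U$ and a Borel family $(P_x)_{x\in U}$ of nonzero polynomials of degree at most two, nonnegative on $I$, such that
\begin{equation}\label{slices}
|F_t(A)|=\int_A P_x(t)\,d\nu(x)
\end{equation}
for every $t\in I$ and every Borel set $A\subset U$. For every Borel function $g\ge0$,
\begin{equation}\label{fubini}
\int_{\Phi(U\times I)}g=\int_U\int_I g(\Phi(x,t))P_x(t)\,dt\,d\nu(x).
\end{equation}
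In particular, every continuous flat foliation of codimension two is absolutely continuous.
\end{theorem}

Spaces of constant curvature have local coordinates in which geodesics are straight. Hence the last assertion also holds for totally geodesic foliations of codimension two in these spaces. We do not settle Question \ref{question} for $d\ge3$; Remark \ref{higher} explains where the proof stops.

Neither the flatness of the leaves nor the requirement that they fill an open set can be dropped. Katok constructed a continuous foliation of a square by real analytic curves, together with a set of full measure that meets each leaf at most once; see \cite{Mi}. Foliations with this behavior also occur in smooth dynamics \cite{RW,SW}. For straight segments, Larman \cite{La} found a compact set of disjoint segments in $\R^3$ whose endpoints have positive measure. A related example in \cite{AKP} consists of a Borel family of disjoint segments and a set of full measure in a cube that meets each segment exactly once. By Lusin's theorem, these segments vary continuously over a compact set of positive measure. Theorem \ref{main} shows that they cannot be completed to a continuous flat foliation near such a set.

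These examples are the reason why the disintegration along segments in Sudakov's approach to the Monge problem \cite{Su} needs an additional hypothesis. The positive results known to us either assume that the direction field is countably Lipschitz \cite{AKP}, or use that the segments come from a potential \cite{BG,CFM,Ca,TW}. Continuous geodesic foliations in dimension three have been studied from the topological side in \cite{GW,Ha,Ze}.

We start from a familiar observation: if $c$ is smooth, then the Jacobian of $F_t$ is a polynomial in $t$. This underlies McCann's displacement convexity \cite{Mc} and the proof of the polynomial Wolff axioms by Katz and Rogers \cite{KR}. Fu and Gan \cite{FG} combined it with winding numbers to study families of lines under H\"older or Sobolev assumptions, and we borrow this use of winding numbers. With no regularity one cannot simply approximate $c$, since signed area is not continuous under uniform convergence. For example, the loops $N^{-1/2}e^{iN\sigma}$, $0\le\sigma\le2\pi$, shrink to a point but have signed area $\pi$.

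The new step is to slice the family of lines that pass through one edge of a rectangle. Each of these lines lies in a plane containing the edge. Within one such plane, disjoint lines keep their order. This bounds the winding number of the image of the edge, and it allows us to integrate that winding number exactly.

For lines in $\R^3$, Theorem \ref{main} gives several estimates that do not depend on the modulus of continuity of $c$. Define the maximal function along the leaves by
\begin{equation}
Mg(\Phi(x,t)):=\sup_{t\in J\subset I}\frac1{|J|}\int_J|g(\Phi(x,s))|\,ds,
\end{equation}
where $J$ ranges over open intervals.

\begin{theorem}\label{apps}
Let $(n,d)=(3,2)$, and let $(U,I,c)$ be a chart with $I$ bounded.
\begin{enumerate}
\item For every Borel set $A\subset U$ and every $t\in I$,
\begin{equation}\label{wolff}
|F_t(A)|\le 4|I|^{-1}|\Phi(A\times I)|.
\end{equation}
\item For $3<p<\infty$, we have $\|Mg\|_{L^p(\Phi(U\times I))}\le C_p\|g\|_{L^p(\Phi(U\times I))}$.
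\item The distribution $\dv c$ is a signed Radon measure on $U$.
\item Let $\rho_0\in L^1(U)$ and $0\le\rho_0\le1$. The image of the measure $\rho_0(x)\,dx\,dt$ under $\Phi$ has a density $\rho$, and for every $\lambda>0$,
\begin{equation}\label{weak}
|\{\rho>\lambda\}|\le 6|I|\lambda^{-3/2}\|\rho_0\|_{L^1}.
\end{equation}
\item There is a countable set $S\subset I$ such that, for all $t,t'\in I\setminus S$, the holonomy $F_{t'}\circ F_t^{-1}$ maps null sets to null sets.
\end{enumerate}
\end{theorem}

The constant $4$, the range $p>3$ and the exponent $3/2$ are sharp, and the exceptional set $S$ can be any countable set. Parts (3) and (4) can be read as statements about the pressureless Euler equations in the plane, for a continuous velocity field that is constant along its trajectories.

\medskip

\noindent{\bf Organization of the paper.} Section 2 reduces Theorem \ref{main} to a statement about areas and introduces crossing numbers. Section 3 treats the model case of lines in $\R^3$, which contains the main argument. Section 4 deduces the case $n>3$, and Section 5 proves Theorem \ref{apps}. The appendix contains the examples that show sharpness.

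\medskip

\noindent{\bf Notation.}
\begin{itemize}
\item $|E|$ is the Lebesgue measure of $E$ in the ambient space. The symbol $\one(\cdot)$ equals $1$ if the statement inside holds, and $0$ otherwise.
\item $A\Subset U$ means that the closure of $A$ is a compact subset of $U$.
\item When $n-d=1$, we regard $c(x)$ as a vector in $\R^d$.
\end{itemize}

\section{Preliminaries}

We first reduce Theorem \ref{main} to the assertion that the areas of slices are polynomials. We then record a way of computing winding numbers of continuous paths.

\subsection{Some reductions}

Let us check that every point of a continuous flat foliation lies in a chart. After an affine change of coordinates, the point is the origin and $V(0)=\{0\}\times\R^{n-d}$. For small $x$ we can write $V(x,0)=\{(c(x)t,t):t\in\R^{n-d}\}$ with $c$ continuous. If $U$ and $I$ are small balls, then $\Phi(\{x\}\times I)$ lies in the leaf through $(x,0)$. If $\Phi(x,t)=\Phi(x',t)=p$, then $V(x,0)=V(p)=V(x',0)$. Hence $c(x)=c(x')$, and so $x=x'$. This is \eqref{inj}.

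In any chart, invariance of domain shows that $\Phi$ and each $F_t$ are homeomorphisms onto open sets. Therefore
\begin{equation}
\mu_t(A):=|F_t(A)|
\end{equation}
defines a Radon measure on $U$. We will prove the following.

\begin{theorem}\label{poly}
Let $d=2$. For every Borel set $A\Subset U$, the function $t\mapsto\mu_t(A)$ agrees on $I$ with a polynomial of degree at most two.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{main} assuming Theorem \ref{poly}]
Since $I$ is open, there are points $t^1,\dots,t^N\in I$ and polynomials $L_1,\dots,L_N$ of degree at most two such that $P=\sum_jP(t^j)L_j$ for every polynomial $P$ of degree at most two, and $L_j(t^i)=\delta_{ij}$. Set
\begin{equation}
\nu:=\sum_j\mu_{t^j},\qquad P_x(t):=\sum_j\frac{d\mu_{t^j}}{d\nu}(x)L_j(t).
\end{equation}
Theorem \ref{poly} gives \eqref{slices} for all Borel sets $A\Subset U$.

Apply this at every rational point $t\in I$. By continuity in $t$, we get $P_x\ge0$ on $I$ for $\nu$-almost every $x$. Also $\sum_jP_x(t^j)=1$ for $\nu$-almost every $x$, so $P_x\ne0$. On the remaining $\nu$-null Borel set we redefine $P_x=1$. Monotone convergence now extends \eqref{slices} to all Borel sets.

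By Fubini's theorem in $\R^n$,
\begin{equation}
\int_{\Phi(U\times I)}g=\int_I\int_{F_t(U)}g(y,t)\,dy\,dt=\int_I\int_Ug(\Phi(x,t))\,d\mu_t(x)\,dt.
\end{equation}
Inserting \eqref{slices} gives \eqref{fubini}. A nonzero polynomial vanishes only on a null set, so absolute continuity follows by taking $g$ to be the indicator function of $E$.
\end{proof}

\subsection{Crossing numbers}

Identify $\R^2$ with $\mathbb C$, and let $\Arg$ take values in $(-\pi,\pi]$. Let $y=(y_1,y_2)\in\R^2$. Consider a continuous path $\gamma:[\sigma_0,\sigma_1]\to\R^2\setminus\{y\}$ whose endpoints are not on the horizontal line through $y$. Let $\Theta(\gamma,y)$ be the increment along $\gamma$ of a continuous branch of $\arg(\gamma-y)$. Define
\begin{equation}
N(\gamma,y):=\frac1{2\pi}\Big(\Theta(\gamma,y)-\Arg(\gamma(\sigma_1)-y)+\Arg(\gamma(\sigma_0)-y)\Big).
\end{equation}
This number is additive under concatenation and changes sign when the path is reversed. For a closed path, it is the winding number around $y$.

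\begin{lemma}\label{cross}
If $\gamma$ meets the horizontal line through $y$ only to the right of $y$, then $N(\gamma,y)=0$. If it meets this line only to the left of $y$, then
\begin{equation}
N(\gamma,y)=\one(\gamma_2(\sigma_1)<y_2)-\one(\gamma_2(\sigma_0)<y_2),
\end{equation}
where $\gamma_2$ is the second coordinate of $\gamma$.
\end{lemma}

\begin{proof}
In the first case $\Arg(\gamma-y)$ is continuous along $\gamma$. In the second case the branch of the argument with values in $(0,2\pi)$ is continuous along $\gamma$. This branch equals $\Arg$ above the line and $\Arg+2\pi$ below it.
\end{proof}

\section{The model case: lines in $\R^3$}

Throughout this section $(n,d)=(3,2)$, so $I$ is an open interval and $F_t(x)=x+tc(x)$. Our aim is the following formula.

\begin{proposition}\label{rect}
Let $Q\subset U$ be a closed rectangle with outward unit normal $\bn$. There is a number $D_Q$ such that, for every $t\in I$, we have $\mu_t(\partial Q)=0$ and
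\begin{equation}\label{rectformula}
\mu_t(Q)=|Q|+t\int_{\partial Q}c\cdot\bn+D_Qt^2.
\end{equation}
\end{proposition}

Let us first see that this implies Theorem \ref{poly} for $n=3$. Take distinct $t_1,\dots,t_4\in I$, and form the divided difference
\begin{equation}
\kappa:=\sum_{j=1}^4\Big(\prod_{i\ne j}(t_j-t_i)^{-1}\Big)\mu_{t_j}.
\end{equation}
By Proposition \ref{rect}, $\kappa(Q)=0$ for every closed rectangle $Q\subset U$, and $\partial Q$ is null for each $\mu_{t_j}$. Every open set $O\Subset U$ is a countable union of closed dyadic squares with disjoint interiors. Hence $\kappa(O)=0$. By outer regularity, $\kappa(A)=0$ for every Borel set $A\Subset U$. Thus all third divided differences of $t\mapsto\mu_t(A)$ vanish, and this function is a polynomial of degree at most two.

To prove Proposition \ref{rect}, we compare the image of each edge of $Q$ with the chord joining its endpoints.

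\subsection{One edge}

Let $b=(b_1,b_2):[0,L]\to\R^2$ be continuous. Let $\bar b$ be the affine function that agrees with $b$ at $0$ and $L$. Set
\begin{equation}
\gamma_t(\sigma):=(\sigma,0)+tb(\sigma),\qquad\bar\gamma_t(\sigma):=(\sigma,0)+t\bar b(\sigma).
\end{equation}
Denote by $w_t(y)$ the winding number around $y$ of the closed path formed by $\gamma_t$ followed by the reverse of $\bar\gamma_t$. It is defined and locally constant off this path, and it vanishes outside a bounded set.

\begin{lemma}\label{edge}
Suppose that $\gamma_t$ is injective for every $t\in I$. Then there is a number $D$ such that, for every $t\in I$:
\begin{enumerate}
\item the set $\gamma_t([0,L])$ has area zero;
\item $|w_t|\le1$ almost everywhere;
\item we have
\begin{equation}\label{edgeformula}
\int_{\R^2}w_t=t\int_0^L(\bar b_2-b_2)\,d\sigma+Dt^2.
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
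All three assertions are trivial for $t=0$. Fix $T>0$ with $[-T,T]\subset I$. For $a\in\R$ and $t\in I$, define
\begin{equation}
Z_a:=\{\sigma\in[0,L]:b_2(\sigma)=a\},\qquad\phi_t(\sigma):=\sigma+tb_1(\sigma).
\end{equation}
For $t\neq0$, the path $\gamma_t$ meets the horizontal line $\{y_2=ta\}$ exactly at the parameters $\sigma\in Z_a$, and there $\gamma_t(\sigma)=(\phi_t(\sigma),ta)$. The point of this slicing is that $Z_a$ does not depend on $t$.

\smallskip

\noindent{\it Step 1. The order on $Z_a$ is preserved.}
Let $\sigma<\sigma'$ belong to $Z_a$. By injectivity, the affine function $t\mapsto\phi_t(\sigma')-\phi_t(\sigma)$ has no zero in $I$. It is positive at $t=0$. Hence
\begin{equation}\label{order}
\phi_t\text{ is strictly increasing on }Z_a\text{ for every }t\in I.
\end{equation}
Taking $t=\pm T$ gives $|b_1(\sigma')-b_1(\sigma)|\le(\sigma'-\sigma)/T$. So $\phi_t$ is Lipschitz on $Z_a$.

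Call $a$ \emph{good} if $|Z_a|=0$ and $a\notin\{b_2(0),b_2(L)\}$. The sets $Z_a$ are disjoint, so all but countably many $a$ are good. For good $a$, the set $\phi_t(Z_a)$ is null in $\R$. Fubini's theorem now gives (1).

\smallskip

\noindent{\it Step 2. A formula for the winding number.}
Fix a good $a$. We call the components of $[0,L]\setminus Z_a$ \emph{gaps}. On each gap, $b_2-a$ has a constant sign.

Since $Z_a$ is compact, \eqref{order} gives an order preserving bijection $G\mapsto G_t$ from the gaps to the components of $\R\setminus\phi_t(Z_a)$. A gap $(\sigma,\sigma')$ with endpoints in $Z_a$ corresponds to $(\phi_t(\sigma),\phi_t(\sigma'))$. The gaps containing $0$ and $L$ correspond to the left and the right unbounded component. If $Z_a$ is empty, the only gap corresponds to $\R$. Let $g_{t,a}$ be the indicator function of
\begin{equation}
\bigcup\{G_t:\ b_2<a\text{ on the gap }G\}.
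\end{equation}

Let $t\ne0$, and let $y=(y_1,ta)$ with $y_1\in G_t$. Choose $\sigma^*\in G$. By \eqref{order}, the restriction of $\gamma_t$ to $[0,\sigma^*]$ meets the horizontal line through $y$ only to the left of $y$. The restriction to $[\sigma^*,L]$ meets it only to the right. Lemma \ref{cross} yields
\begin{equation}\label{Ngamma}
\begin{split}
N(\gamma_t,y)&=\one(tb_2(\sigma^*)<ta)-\one(tb_2(0)<ta)\\
&=\sgn(t)\big(g_{t,a}(y_1)-\one(b_2(0)<a)\big).
\end{split}
\end{equation}

Since $a\ne b_2(0)$, the set $\{\bar b_2=a\}$ has at most one point, so the analogue of \eqref{order} for $\bar b$ holds automatically. The same construction therefore gives a function $\bar g_{t,a}$ and a formula like \eqref{Ngamma} for $\bar\gamma_t$. Subtracting the two formulas, we obtain
\begin{equation}\label{winding}
w_t(y_1,ta)=\sgn(t)\big(g_{t,a}(y_1)-\bar g_{t,a}(y_1)\big)\quad\text{for almost every }y_1.
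\end{equation}
This proves (2).

\smallskip

\noindent{\it Step 3. Integration.}
The functions $g_{t,a}$ and $\bar g_{t,a}$ agree near $-\infty$, where both equal $\one(b_2(0)<a)$. They also agree near $+\infty$, where both equal $\one(b_2(L)<a)$. For good $a$ and all $t\in I$, including $t=0$, we may thus define
\begin{equation}
\Lambda_a(t):=\int_\R(g_{t,a}-\bar g_{t,a})\,dy_1.
\end{equation}

We claim that $\Lambda_a$ is affine. Let $J\subset I$ be a compact interval, and take $R>L+\sup_{t\in J}|t|\,\|b_1\|_\infty$. For every gap $G$, the length of $G_t\cap[-R,R]$ is an affine function of $t\in J$, because its endpoints are. The integral $\int_{-R}^Rg_{t,a}$ is a convergent sum of such lengths, so it is affine on $J$. The same is true for $\bar g_{t,a}$, and the two functions agree outside $[-R,R]$. This proves the claim.

At $t=0$ the map $\phi_0$ is the identity, so
\begin{equation}
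\Lambda_a(0)=\int_0^L\big(\one(b_2(\sigma)<a)-\one(\bar b_2(\sigma)<a)\big)\,d\sigma.
\end{equation}
It follows that $a\mapsto\Lambda_a(0)$ is integrable, with
\begin{equation}\label{lambda0}
\int_\R\Lambda_a(0)\,da=\int_0^L(\bar b_2-b_2)\,d\sigma.
\end{equation}

For $t\ne0$, the function $w_t$ is integrable by (2). By \eqref{winding}, Fubini's theorem and the substitution $y_2=ta$, the function $a\mapsto\Lambda_a(t)$ is integrable and
\begin{equation}\label{total}
\int_{\R^2}w_t=t\int_\R\Lambda_a(t)\,da.
\end{equation}
Finally, write $\Lambda_a(t)=\Lambda_a(0)+tT^{-1}(\Lambda_a(T)-\Lambda_a(0))$ in \eqref{total} and use \eqref{lambda0}. This gives \eqref{edgeformula}.
\end{proof}

\subsection{Adding up the edges}

\begin{proof}[Proof of Proposition \ref{rect}]
Orient $\partial Q$ counterclockwise, with vertices $p_1,\dots,p_4$ and $p_5=p_1$. We first compute the winding number of the closed path $F_t(\partial Q)$.

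If $y\notin F_t(Q)$, then $F_t|_Q$ contracts this path in $\R^2\setminus\{y\}$, so the winding number is $0$. Suppose that $y=F_t(x)$ with $x$ in the interior of $Q$. By \eqref{inj}, the paths $F_s(\partial Q)-F_s(x)$ avoid the origin for all $s$ between $0$ and $t$. So the winding number is the same as at $s=0$, where it is $1$.

Let $\bar c$ be the function on $\partial Q$ that is affine on each edge and agrees with $c$ at the vertices. For each edge $e$, let $w_{e,t}$ be the winding number of $F_t(e)$ followed by its reversed chord. After a rotation and a translation, $e$ is the segment from $(0,0)$ to $(L,0)$, and its outward normal is $(0,-1)$. Lemma \ref{edge} shows that $|F_t(e)|=0$, that $w_{e,t}$ is integrable, and that
\begin{equation}\label{edges}
\int_{\R^2}w_{e,t}=t\int_e(c-\bar c)\cdot\bn+D_et^2
\end{equation}
for some number $D_e$. In particular $\mu_t(\partial Q)=0$.

Let $W_t$ be the winding number of the closed polygon with vertices $F_t(p_1),\dots,F_t(p_4)$. Its integral is the signed area of the polygon:
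\begin{equation}\label{polygon}
\int_{\R^2}W_t=\frac12\sum_{j=1}^4\det\big(F_t(p_j),F_t(p_{j+1})\big)=|Q|+t\int_{\partial Q}\bar c\cdot\bn+D_0t^2.
\end{equation}
Indeed, the coefficient of $t$ in the middle expression is
\begin{equation}
\sum_{j=1}^4\det\Big(\frac{c(p_j)+c(p_{j+1})}2,\ p_{j+1}-p_j\Big)=\int_{\partial Q}\bar c\cdot\bn.
\end{equation}

Winding numbers are additive, and the paths and chords involved have area zero. Hence the indicator function of $F_t(Q)$ equals $W_t+\sum_ew_{e,t}$ almost everywhere. Integrating and using \eqref{edges} and \eqref{polygon}, we arrive at \eqref{rectformula}.
\end{proof}

\section{A proof for the case $n>3$}

We now prove Theorem \ref{poly} for $d=2$ and any $n$. Fix a Borel set $A\Subset U$ and write $h(t):=\mu_t(A)$.

Let $t_0\in I$ and $v\in\R^{n-2}\setminus\{0\}$. Set
\begin{equation}
U':=F_{t_0}(U),\qquad I':=\{s\in\R:t_0+sv\in I\},\qquad c'(y):=c(F_{t_0}^{-1}(y))v.
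\end{equation}
Then $y+sc'(y)=F_{t_0+sv}(F_{t_0}^{-1}(y))$, so $(U',I',c')$ is a chart in $\R^3$. Apply the result of Section 3 to the set $F_{t_0}(A)\Subset U'$. We see that $h$ is a polynomial of degree at most two on every segment in $I$.

Take an open box $B\subset I$ with sides parallel to the axes. Lagrange interpolation in one variable at a time shows that $h$ agrees on $B$ with a polynomial $q$. The restriction of $q$ to every line through $B$ has degree at most two. Looking at the top homogeneous part of $q$, we find $\deg q\le2$. Each point of $I$ is joined to the center of $B$ by a segment in $I$. On this segment $h$ and $q$ are polynomials that agree on a subsegment, so they agree throughout. Hence $h=q$ on $I$. This completes the proofs of Theorems \ref{poly} and \ref{main}.

\begin{remark}\label{higher}\rm
In codimension $d$, the lines through a face of a box can again be sliced by hyperplanes containing that face. The set $Z_a$ is then a closed subset of $\R^{d-1}$, and one has to follow the volumes of its complementary components. For $d=2$ these components are intervals, and their lengths are determined by two endpoints. For $d\ge3$ they may have rough boundaries, and we have no substitute for Step 3 in Lemma \ref{edge}.
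\end{remark}

\section{A proof of Theorem \ref{apps}}

Here $(n,d)=(3,2)$, and $\nu$ and $P_x$ are as in Theorem \ref{main}. We need two elementary facts about polynomials.

\begin{lemma}\label{quad}
Let $P\ne0$ be a polynomial of degree at most two that is nonnegative on a bounded interval $J$, and let $m:=\sup_JP$. Then
\begin{equation}\label{quad1}
m\le\frac4{|J|}\int_JP,
\end{equation}
and for every $\epsilon>0$,
\begin{equation}\label{quad2}
|\{t\in J:P(t)\le\epsilon m\}|\le6\epsilon^{1/2}|J|.
\end{equation}
\end{lemma}

\begin{proof}
We may assume that $J=[0,1]$. Let $\ell$ be the affine function with $\ell(0)=P(0)^{1/2}$ and $\ell(1)=-P(1)^{1/2}$. Then $P=\ell^2+\beta t(1-t)$ for some $\beta$. We have $\beta\ge0$, as one sees at a zero of $\ell$ in $[0,1]$, using the derivative of $P$ if that zero is an endpoint. Expanding $\ell$ in the orthonormal functions $1$ and $\sqrt3(2t-1)$ gives
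\begin{equation}
\ell(t)^2\le\big(1+3(2t-1)^2\big)\int_0^1\ell^2\le4\int_0^1\ell^2.
\end{equation}
Also $t(1-t)\le\frac32\int_0^1s(1-s)\,ds$. This proves \eqref{quad1}.

If the set in \eqref{quad2} has measure $\delta>0$, then it contains three points at mutual distances at least $\delta/3$. Lagrange interpolation at these points gives $m\le27\delta^{-2}\epsilon m$. Hence $\delta\le6\epsilon^{1/2}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{apps}]
(1) Apply \eqref{quad1} to $P_x$ on $I$ and integrate over $A$ with respect to $\nu$. By \eqref{slices} and \eqref{fubini}, this gives \eqref{wolff}.

\smallskip

(2) We use Muckenhoupt's theorem \cite{Mu} in the following form. Let $1<p<\infty$, and let $w$ be a weight on an interval $I$ such that
\begin{equation}\label{Ap}
\Big(\frac1{|J|}\int_Jw\Big)\Big(\frac1{|J|}\int_Jw^{-1/(p-1)}\Big)^{p-1}\le K
\end{equation}
for all intervals $J\subset I$. Then the Hardy--Littlewood maximal operator of $I$ is bounded on $L^p(I,w\,dt)$, with a bound depending only on $p$ and $K$.

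If $p>3$, then $1/(p-1)<1/2$. So \eqref{quad2} gives
\begin{equation}
\frac1{|J|}\int_JP_x^{-1/(p-1)}\le C_p\big(\sup_JP_x\big)^{-1/(p-1)}.
\end{equation}
Thus $w=P_x$ satisfies \eqref{Ap} with $K$ depending only on $p$. Apply the theorem on each leaf, and integrate the $p$-th powers using \eqref{fubini}.

\smallskip

(3) Take $T>0$ with $[-T,T]\subset I$, and set $\alpha:=(\mu_T-\mu_{-T})/(2T)$. By \eqref{rectformula}, $\alpha(Q)=\int_{\partial Q}c\cdot\bn$ for every closed rectangle $Q\subset U$. Let $\chi_\epsilon$ be $\epsilon^{-2}$ times the indicator function of $[-\epsilon/2,\epsilon/2]^2$. On a given open set $O\Subset U$ and for small $\epsilon$, the function $c*\chi_\epsilon$ is $C^1$, and the identity just obtained says that $\dv(c*\chi_\epsilon)=\alpha*\chi_\epsilon$. Letting $\epsilon\to0$ gives $\dv c=\alpha$.

\smallskip

(4) By \eqref{slices} at $t=0$, we have $dx=P_x(0)\,d\nu(x)$. Since $P_x(t)>0$ for almost every $t\in I$, formula \eqref{fubini} shows that the density exists and is given by
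\begin{equation}
\rho(\Phi(x,t))=\rho_0(x)\frac{P_x(0)}{P_x(t)}.
\end{equation}
Where $\rho>\lambda$, we have $P_x(t)<\lambda^{-1}\rho_0(x)P_x(0)\le\lambda^{-1}\sup_IP_x$. Therefore \eqref{fubini} and \eqref{quad2} give
\begin{equation}
|\{\rho>\lambda\}|\le\int_U\lambda^{-1}\rho_0(x)P_x(0)\cdot6\lambda^{-1/2}|I|\,d\nu(x)=6|I|\lambda^{-3/2}\|\rho_0\|_{L^1}.
\end{equation}

\smallskip

(5) A zero of $P_x$ in the open interval $I$ is a double zero, so there is at most one. The sets $\{x:P_x(t)=0\}$, $t\in I$, are therefore disjoint. Since $\nu$ is $\sigma$-finite, they are $\nu$-null for all $t$ outside a countable set $S$. For $t\notin S$, the measures $\mu_t$ and $\nu$ have the same null sets by \eqref{slices}.
\end{proof}

\section{Appendix: Examples}

We close with examples in $\R^3$. They show that $c$ need not have any further regularity and that Theorem \ref{apps} cannot be improved.

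\subsection{Rough foliations}

Let $f:\R\to\R$ be any continuous function, and set $c(x)=(f(x_2),0)$. Each $F_t$ is a shear, so $(\R^2,\R,c)$ is a chart. In particular $c$ need not be H\"older continuous or of bounded variation. Thus the divergence in Theorem \ref{apps}(3) cannot be replaced by the full gradient.

\subsection{The constant and the exponents}

Let $U$ be the unit disc and $x^\perp=(-x_2,x_1)$. Take $I=(-\epsilon,1)$ and $c(x)=-3x+\epsilon x^\perp$ with $\epsilon>0$. This is a chart, and
\begin{equation}
|F_t(U)|=\pi\big((1-3t)^2+\epsilon^2t^2\big).
\end{equation}
As $\epsilon\to0$, the supremum of this function over $I$ tends to $4\pi$, and its average tends to $\pi$. So the constant in \eqref{wolff} is sharp.

Next take $I=(-1,1)$ and $c(x)=-x$. We may choose $\nu$ to be Lebesgue measure and $P_x(t)=(1-t)^2$. For small $\delta>0$, let
\begin{equation}
g(\Phi(x,t))=(1-t)^{-1}\one(t<1-\delta).
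\end{equation}
Then $\|g\|_{L^p}\le C(\log(2/\delta))^{1/3}$ for $1\le p\le3$, while $Mg\ge\frac12\log(2/\delta)$ everywhere. So Theorem \ref{apps}(2) fails for $p\le3$. In the same chart, $\rho_0=1$ gives $\rho=(1-t)^{-2}$. Then $|\{\rho>\lambda\}|=\frac\pi3\lambda^{-3/2}$ for $\lambda\ge1$, which shows that the exponent in \eqref{weak} is sharp.

\subsection{Exceptional planes}

\begin{proposition}
Let $S=\{t_1,t_2,\dots\}\subset\R$ be any countable set. There is a chart $(\R^2,\R,c)$ whose leaves fill $\R^3$ and which has the following property. The measures $\mu_t$ with $t\notin S$ all have the same null sets. For $t\in S$ and $t'\notin S$, the holonomy $F_{t'}\circ F_t^{-1}$ maps some null set to a set of positive measure.
\end{proposition}

\begin{proof}
Choose pairwise disjoint compact null sets $K_k\subset\R$ and nonconstant continuous nondecreasing functions $f_k$ such that $df_k$ is supported on $K_k$ and $\sum_k(1+t_k^2)\|f_k\|_\infty<\infty$. Translates of the Cantor function, multiplied by small constants, will do. Write
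\begin{equation}
\psi_t(s):=s+\sum_k(t-t_k)^2f_k(s)=a_0(s)+ta_1(s)+t^2a_2(s),
\end{equation}
and define
\begin{equation}
H_t(s,r):=\big(a_0(s)+ta_1(s)-tr,\ r+ta_2(s)\big).
\end{equation}
Composing $H_t$ with the area preserving shear $(y_1,y_2)\mapsto(y_1+ty_2,y_2)$ gives the map
\begin{equation}
(s,r)\mapsto(\psi_t(s),\ r+ta_2(s)).
\end{equation}
Since $\psi_t$ is an increasing homeomorphism of $\R$, the map $H_t$ is a homeomorphism of $\R^2$. It is affine in $t$, so $F_t:=H_t\circ H_0^{-1}$ defines a chart whose leaves fill $\R^3$.

In the coordinates $(s,r)$, Fubini's theorem gives
\begin{equation}
\mu_t=\Big(ds+\sum_k(t-t_k)^2\,df_k\Big)\otimes dr.
\end{equation}
For $t\notin S$ all the coefficients are positive, so these measures have the same null sets. The set $K_k\times[0,1]$ is null for $\mu_{t_k}$ and has positive measure for every other $\mu_t$.
\end{proof}

\end{document}
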